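\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\renewcommand\H{{\mathbf{H}}}
\renewcommand\S{{\mathcal{S}}}
\newcommand\e{{\mathbf{e}}}
\newcommand\E{{\mathrm{E}}}
\newcommand\A{{\mathcal{A}}}
\newcommand\M{{\mathcal{M}}}
\newcommand\X{{\mathcal{X}}}
\newcommand\PP{{\mathcal{P}}}
\newcommand\uE{{\underline{E}}}
\newcommand\eps{{\varepsilon}}
\newcommand\dist{{\operatorname{dist}}}
\newcommand\osc{{\operatorname{osc}}}
\newcommand\avg{\operatorname{avg}}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
  \newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
  \newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Sharp spacetime bounds for wave maps]{Sharp spacetime bounds for large energy wave maps}
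\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that wave maps of energy $E$ from $\R^{1+2}$ to hyperbolic space $\H^m$, or to any closed manifold of negative curvature, obey a scale-invariant Strichartz estimate with a constant of size $\exp(O(E))$. For $\H^m$ we also show that the constant grows at least like $\exp(E/4\pi)$. The earlier large data bounds were not explicit. The proof is an induction on energy in which finite speed of propagation and Lorentz boosts take the place of large data perturbation theory. It also gives a bound depending only on the energy for every closed target, below the energy of the first harmonic sphere.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wave maps}

This paper determines how the spacetime size of a two-dimensional wave map into hyperbolic space grows with its energy.

Let $N$ be a Riemannian manifold, and give $\R^{1+2}$ the metric $-dt^2+dx_1^2+dx_2^2$. By a \emph{wave map} we shall mean a smooth map $\phi:\R^{1+2}\to N$ that solves
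\begin{equation}\label{cov}
(\phi^*\nabla)^\alpha\partial_\alpha\phi=0.
\end{equation}
This equation is invariant under translations, dilations and Lorentz transformations. The energy
$$\E(\phi):=\frac12\int_{\R^2}|\partial_t\phi|^2+|\partial_x\phi|^2\ dx$$
is conserved, and is not changed by dilations. When $N$ is closed, we write $E_*(N)\in(0,+\infty]$ for the infimum of the energies of the non-constant harmonic maps from $\R^2$ to $N$.

Global regularity for small energy is due to Tao \cite{tao:2} for spheres, to Krieger \cite{krieger} for $\H^2$, and to Tataru \cite{tataru} for all closed targets. For large energy it was proved by Tao \cite{tao:3,tao:5} for $\H^m$, by Krieger and Schlag \cite{ks} for $\H^2$, and by Sterbenz and Tataru \cite{st1,st2} for closed targets and their covers at energies below $E_*(N)$. If $N$ has negative curvature then $E_*(N)=+\infty$. In all these cases, then, smooth initial data give rise to a wave map in the above sense.

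The large energy results are qualitative. The approaches of \cite{tao:3,tao:5} and \cite{ks} bound a spacetime norm of $\phi$ by some function of the energy. They argue by contradiction from a minimal counterexample, using a large data perturbation theory such as that of \cite{tao:5}, and they do not say what this function is. The approach of \cite{st2} shows that each individual solution has finite norm, and the problem of finding a constructive bound in terms of the energy is raised in \cite[Section 1.2]{st2}. For radial maps into spheres, a non-explicit bound in terms of the energy is given in \cite{ckl}.

\subsection{Spacetime bounds}

We measure the size of a wave map by
$$\S_p(\phi):=\int_\R\ \sup_{x\neq y}\frac{\dist(\phi(t,x),\phi(t,y))^p}{|x-y|}\ dt,$$
where $\dist$ is the distance in $N$. This is the $p^{\rm th}$ power of the Strichartz norm $L^p_t\dot C^{1/p}_x$. It is scale-invariant and involves no choice of gauge. For a free wave one has $\S_p(\phi)\leq C_p\E(\phi)^{p/2}$ when $p>4$. Our main result is the following.

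\begin{theorem}[Exponential upper bound]\label{main}
Let $N$ be a closed manifold of negative sectional curvature, or the universal cover of one (for instance $N=\H^m$ with $m\geq2$). Then there are constants $p_0,C$ depending only on $N$ such that every wave map $\phi:\R^{1+2}\to N$ of finite energy $E$ obeys
$$\S_p(\phi)\leq C_pE^{p/2}e^{CE}$$
for all $p_0\leq p<\infty$. Here $C_p$ depends only on $N$ and $p$.
\end{theorem}

One might expect that the exponential is an artefact of the proof, and that a defocusing equation should obey polynomial bounds. This is not so.

\begin{theorem}[Exponential lower bound]\label{lower}
Let $m\geq2$. For every sufficiently large $E$ there is a wave map $\phi:\R^{1+2}\to\H^m$ of energy at most $E$, with data constant outside a compact set, such that
$$\S_p(\phi)\geq c_pe^{E/4\pi}$$
for all $1\leq p<\infty$. Here $c_p>0$ depends only on $p$.
\end{theorem}

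Thus for $N=\H^m$ and $p\geq p_0$, the logarithm of $\sup\{\S_p(\phi):\E(\phi)\leq E\}$ is comparable to $E$ as $E\to\infty$.

The curvature enters the proof of Theorem \ref{main} at only one point. Using a compactness argument there instead, we obtain a result for all closed targets.

\begin{theorem}[Uniform bound below the threshold]\label{closed}
Let $N$ be any closed Riemannian manifold, and let $0<E_0<E_*(N)$. Then there is a constant $p_0=p_0(N,E_0)$ such that every wave map $\phi:\R^{1+2}\to N$ of energy $E\leq E_0$ obeys
$$\S_p(\phi)\leq C(N,E_0,p)E^{p/2}$$
for all $p_0\leq p<\infty$.
\end{theorem}

\begin{remark}
The only result about wave maps that is quoted in the proof of Theorem \ref{main} is the small energy theorem. The price is that $p_0$ is large. We do not reach the full linear range $p>4$, and we do not estimate the stronger iteration norms of \cite{tao:5,ks,st1}, in terms of which the question in \cite{st2} is phrased.
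\end{remark}

\begin{remark}
For the defocusing energy-critical wave equation on $\R^{1+3}$, Tao \cite{tao:nlw} proved a spacetime bound that is exponential in a power of the energy. Arguments of that kind cut the time axis into intervals on which the solution is close to a free wave. For wave maps the large data perturbation theory needed for this is very costly, and we avoid it altogether.
\end{remark}

\subsection{Organisation of the paper}

Section \ref{notation-sec} fixes notation, and Section \ref{lower-sec} proves Theorem \ref{lower} by truncating an explicit solution.

The upper bounds rest on a dispersal estimate (Theorem \ref{dispersal}). Suppose that an amount $E$ of energy is concentrated near one point, with very little energy around it. The estimate says that, $L$ logarithmic scales later, the energy near any point is at most $E'$ \emph{in a suitable Lorentz frame}, where $E'e^{E'}=e^{-cL}Ee^E$. The freedom to change frame is what deals with energy travelling along the light cone. In Section \ref{induct-sec} we deduce Theorems \ref{main} and \ref{closed} from this estimate by an induction on energy.

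In Section \ref{dispersal-sec} we pass to hyperbolic coordinates, in which \eqref{cov} becomes a damped equation. This reduces the dispersal estimate to a coercivity estimate (Proposition \ref{coercive}): if little energy is dissipated, then little energy is present. For negatively curved targets the constants in that estimate do not depend on the energy, and this is the source of the sharp rate. After drawing a consequence of the small energy theory in Section \ref{small-sec}, we prove the coercivity estimate in Sections \ref{neg-sec} and \ref{closed-sec}.

Several ideas are borrowed. Induction on energy is due to Bourgain \cite{bourgain}, and Kenig and Merle \cite{km} used Lorentz boosts to lower the energy in such an induction. Our covering argument is modelled on the quantitative stratification of Cheeger and Naber \cite{cn} and Naber and Valtorta \cite{nv}. The Morawetz identity \eqref{morawetz} is used in \cite{grillakis,tao:forges,st2}. Composing with a convex function is a classical device for harmonic maps \cite{gordon}. Lemma \ref{equi} is a quantitative form of \cite[Proposition 5.1]{st2}, and the compactness argument in Section \ref{closed-sec} follows the pattern of \cite{st2}.

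\section{Notation and basic estimates}\label{notation-sec}

\subsection{The two cases}

We treat the upper bounds together, assuming one of the following.
\begin{itemize}
\item[(a)] $N$ is the universal cover of a closed manifold $N_0$ of negative curvature. We put $E_0:=+\infty$.
\item[(b)] $N=N_0$ is closed and $0<E_0<E_*(N)$. We fix a finite $E_1$ with $E_0<E_1<E_*(N)$.
\end{itemize}
Case (a) suffices for Theorem \ref{main}, because wave maps lift to the universal cover and lifting does not decrease distances. We embed $N_0$ isometrically in a Euclidean space.

The notations $X\lesssim Y$ and $X=O(Y)$ mean that $|X|\leq CY$, where $C$ depends only on $N$ in case (a), and on $N,E_0,E_1$ in case (b). Any further dependence, in particular on $p$, is shown by a subscript. The letter $E$ always denotes a finite number. We put
$$\uE:=\min(E,1),\qquad\Psi(E):=Ee^E.$$
Points of spacetime are written $z=(t,x)$, the Euclidean norm of $z$ is $|z|$, and $B(z,r)$ is a Euclidean ball in $\R^{1+2}$. We write $\partial\phi$ for the spacetime gradient and $\avg_\Omega$ for the mean over $\Omega$.

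\subsection{Local energy}

The stress-energy tensor
$$T_{\alpha\beta}:=\langle\partial_\alpha\phi,\partial_\beta\phi\rangle-\tfrac12g_{\alpha\beta}\langle\partial^\gamma\phi,\partial_\gamma\phi\rangle,$$
where $g$ is the Minkowski metric, is divergence-free. It satisfies $T(Y,Y')\geq0$ for future causal vectors $Y,Y'$. This gives the \emph{energy inequality}: the flux of $T(\cdot,\partial_t)$ through an achronal surface lying in the domain of dependence of a set $\Omega\subset\{t=t_0\}$ is at most $\int_\Omega T_{00}\,dx$.

\begin{lemma}[Oscillation at one scale]\label{one-scale}
If $\int_{|x|\leq2r}T_{00}(0,x)\,dx\leq E$, then there is $q\in N$ with
$$\avg_{B(0,r)}\dist(\phi,q)^p\lesssim_pE^{p/2}\qquad(1\leq p<\infty).$$
\end{lemma}

\begin{proof}
For $|t|\leq r$ the energy in $\{|x|\leq r\}$ is at most $E$. Integrating $|\partial_x\phi|$ along line segments, we find $q$ with $\avg_{|x|\leq r}\dist(\phi(0,x),q)\lesssim E^{1/2}$. Integrating $|\partial_t\phi|$ extends this bound to all $|t|\leq r$. Now apply the two-dimensional Poincar\'e--Sobolev inequality to the scalar function $\dist(\phi(t,\cdot),q)$.
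\end{proof}

Let $\Sigma$ be the hyperboloid of future unit timelike vectors, and let $\omega_0:=(1,0,0)$. We think of $U\in\Sigma$ as a Lorentz frame, with Lorentz factor $U^0$.

\begin{definition}[Weighted local energy]
For $r>0$, put
$$V((t,x),\omega_0,r):=\int_{\R^2}\Big(1-\frac{|y-x|}r\Big)_+T_{00}(t,y)\ dy.$$
For general $U\in\Sigma$, define $V(z,U,r)$ by the same formula in inertial coordinates whose time direction is $U$.
\end{definition}

The function $V$ is continuous, and is non-decreasing in $r$. If $r_2\geq2r_1$, then a comparison of the two weights gives
\begin{equation}\label{pinch}
\int_{|x|\leq r_2/2}\min\Big(\frac{|x|}{r_1},1\Big)T_{00}(0,x)\ dx\leq2\big(V(0,\omega_0,r_2)-V(0,\omega_0,r_1)\big).
\end{equation}

\subsection{Hyperbolic coordinates}

The surface $\Sigma$ is a hyperbolic plane. We write $d\omega$, $\nabla_\omega$, $\Delta$ for its area element, gradient and Laplacian. We write $D(\omega,r)$ for a closed geodesic disk, and put $D_R:=D(\omega_0,R)$. Since the spectrum of $-\Delta$ begins at $1/4$, we have the Sobolev inequality
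\begin{equation}\label{sobolev}
\|f\|_{L^p(\Sigma)}\lesssim_p\|\nabla_\omega f\|_{L^2(\Sigma)}\qquad(2\leq p<\infty)
\end{equation}
for compactly supported Lipschitz functions $f$.

Inside the future light cone with vertex $z_0$ we write $z=z_0+e^s\omega$, with $s\in\R$ and $\omega\in\Sigma$. Then $dz=e^{3s}ds\,d\omega$. Dilations and Lorentz transformations fixing $z_0$ act by translations in $s$ and by isometries of $\Sigma$. The unit timelike field $X:=e^{-s}\partial_s$ obeys the Morawetz identity
\begin{equation}\label{morawetz}
\partial^\alpha(T_{\alpha\beta}X^\beta)=e^{-s}|X\phi|^2.
\end{equation}
Thus the flux of $T(\cdot,X)$ through the future boundary of a region is at most the flux through its past boundary. The flux through a hyperboloid $\{s=\mathrm{const}\}$ has density $\e\,d\omega$, where
$$\e:=\tfrac12\big(|\partial_s\phi|^2+|\nabla_\omega\phi|^2\big).$$
In these terms \eqref{morawetz} reads
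\begin{equation}\label{damped}
\partial_s\e=\operatorname{div}_\omega\langle\partial_s\phi,\nabla_\omega\phi\rangle-|\partial_s\phi|^2.
\end{equation}
In particular,
\begin{equation}\label{hyp-energy}
\int_{D(\omega,r)}\e(s')\leq e^{2|s-s'|}\int_{D(\omega,r+|s-s'|)}\e(s).
\end{equation}
Finally, put $\PP:=\Delta-\partial_s^2-\partial_s$. For any smooth $F:N\to\R$, the equation \eqref{cov} gives
\begin{equation}\label{chain}
\PP(F(\phi))=\sum_{i=1}^2\nabla^2F(\nabla_i\phi,\nabla_i\phi)-\nabla^2F(\partial_s\phi,\partial_s\phi),
\end{equation}
where $\nabla_1,\nabla_2$ is an orthonormal frame on $\Sigma$.

\section{A long-lived solution}\label{lower-sec}

In this section we prove Theorem \ref{lower}. Since $\H^2$ is totally geodesic in $\H^m$, we may take $m=2$. In the half-plane model, with metric $(da^2+db^2)/b^2$, the equation \eqref{cov} is
$$\partial^\alpha\partial_\alpha a=\frac2b\,\partial^\alpha a\,\partial_\alpha b,\qquad
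\partial^\alpha\partial_\alpha b=\frac1b\big(\partial^\alpha b\,\partial_\alpha b-\partial^\alpha a\,\partial_\alpha a\big).$$
This system has the solution\footnote{The ansatz $a=t$, $b=b(x)$ leads to Liouville's equation for $-\log b$, and \eqref{liouville} is its standard solution. We make no claim that the solution itself is new.}
\begin{equation}\label{liouville}
a=t,\qquad b=\frac{1+|x|^2}2,
\end{equation}
whose energy density is $T_{00}=2/(1+|x|^2)$.

Let $R\geq2$. Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$, and put $\chi_R:=\chi(\cdot/R)$. Take the initial data
$$a=0,\qquad b=\chi_R\frac{1+|x|^2}2+(1-\chi_R)R^2,\qquad\partial_ta=\chi_R,\qquad\partial_tb=0.$$
They are constant for $|x|\geq2R$, and their energy density is $O(R^{-2})$ for $R\leq|x|\leq2R$. So the energy is $4\pi\log R+O(1)$. The solution $\phi$ is global and smooth \cite{tao:3,ks,st2}, and by finite speed of propagation it agrees with \eqref{liouville} when $|t|+|x|\leq R$. For $|t|\leq R-1$ and $|y|=1$ we therefore have $\dist(\phi(t,0),\phi(t,y))=\log2$, and hence
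$$\S_p(\phi)\geq2(R-1)(\log2)^p.$$
Theorem \ref{lower} follows on taking $R$ to be a small multiple of $e^{E/4\pi}$.

\section{Reduction to a dispersal estimate}\label{induct-sec}

The following theorem contains all that we need to know about the dynamics.

\begin{theorem}[Dispersal estimate]\label{dispersal}
There are a constant $c>0$ and an integer $L_0\geq100$ with the following property. Let $0<E\leq E_0$ and $L\geq L_0$, and let $\phi$ be a wave map with $V(0,\omega_0,1)\leq E$ and
\begin{equation}\label{isolated}
\int_{|x|\leq e^{3L}}\min(|x|,1)\,T_{00}(0,x)\ dx\leq e^{-12L}\uE.
\end{equation}
Put $A:=\{z:e^{L-2}\leq|z|\leq e^L\}$.
\begin{itemize}
\item[(i)] (Loss of energy) For every $z\in A$ there is $U\in\Sigma$ with $U^0\leq e^L$ and
$$\Psi(V(z,U,1/4))\leq e^{-cL}\Psi(E).$$
\item[(ii)] (Small oscillation) There is $q\in N$ such that
$$\avg_A\dist(\phi,q)^p\lesssim_p\big(e^{-cL}\Psi(E)\big)^{p/2}\qquad(2\leq p<\infty).$$
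\end{itemize}
\end{theorem}

We take Theorem \ref{dispersal} for granted until the end of this section. The induction is carried out for a norm that behaves well under Lorentz transformations.

\begin{proposition}[Fractional Sobolev bound]\label{gagliardo}
There is an exponent $p_0$ such that every wave map of energy $E\leq E_0$ obeys
$$\int_{\R^{1+2}}\int_{\R^{1+2}}\frac{\dist(\phi(z),\phi(z'))^{p_0}}{|z-z'|^6}\ dz\,dz'\lesssim\Psi(E)^{p_0/2}.$$
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{closed}, assuming Proposition \ref{gagliardo}]
Let $\osc(z,r)$ be the mean of $\dist(\phi(z_1),\phi(z_2))$ over $z_1,z_2\in B(z,r)$, and put
$$G_p(t):=\sup_{x,r}\ r^{-1}\osc((t,x),r)^p.$$
If $z_1=(t_1,x_1)$ and $z_2$ lie in $B((t,x),r)$, then $|z_1-z_2|+|t_1-t|\leq3r$. H\"older's inequality therefore gives
$$G_{p_0}(t)\lesssim\iint\frac{\dist(\phi(z_1),\phi(z_2))^{p_0}}{(|z_1-z_2|+|t_1-t|)^7}\ dz_1\,dz_2,$$
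and so $\int G_{p_0}\,dt\lesssim\Psi(E)^{p_0/2}$. Lemma \ref{one-scale} shows that $\osc\lesssim E^{1/2}$. Hence
$$\int G_p\,dt\lesssim_pE^{p/2}e^{p_0E/2}\qquad(p\geq p_0).$$
Telescoping over concentric balls about $z=(t,x)$, we have
$$\avg_{B(z,r)}\dist(\phi,\phi(z))\lesssim\sum_{j\geq0}\osc(z,2^{-j}r)\lesssim_p(rG_p(t))^{1/p}.$$
Using this at $(t,x)$ and at $(t,y)$ with $r=2|x-y|$, we obtain $\dist(\phi(t,x),\phi(t,y))^p\lesssim_p|x-y|G_p(t)$. Both theorems follow.
\end{proof}

\subsection{The inductive quantity}

We now prove Proposition \ref{gagliardo}. Let $p\geq2$ be an exponent to be chosen, and put
$$\Lambda:=e^{3L_0+3},\qquad\kappa:=e^{-13L_0}.$$
For a measurable set $Z\subset\R^{1+2}$ write
$$I(Z;r_1,r_2):=\int_Z\int_{r_1\leq|z-z'|\leq r_2}\frac{\dist(\phi(z),\phi(z'))^p}{|z-z'|^6}\ dz'\,dz.$$
Call $z$ an \emph{$E$-point} of $\phi$ if $V(z,U,\Lambda)\leq E$ for some $U\in\Sigma$ with $U^0\leq2$. The $E$-points form a closed set.

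Fix $0<\lambda<1$, and let $M$ be the least constant such that
\begin{equation}\label{M-def}
I(Z;\lambda,1)\leq M\,\Psi(E)^{p/2}
\end{equation}
for every wave map $\phi$, every $0<E\leq E_0$, and every measurable set $Z$ of $E$-points of diameter at most $1$. No assumption is made here on the total energy of $\phi$. Applying Lemma \ref{one-scale} in the frame of one point of $Z$, we see that $M\lesssim_p\lambda^{-6}$, so $M$ is finite. We shall show that if $p$ is large enough, independently of $\lambda$, then
\begin{equation}\label{recursion}
M\leq\tfrac12M+O_p(1).
\end{equation}
This bounds $M$ uniformly in $\lambda$. If $\phi$ has energy $E>0$, then every point is an $E$-point of every dilate of $\phi$. Proposition \ref{gagliardo} then follows from \eqref{M-def} by letting $\lambda\to0$, rescaling, and using monotone convergence. (The case $E=0$ is trivial.)

We first record the cost of a change of frame and scale. It is essential that this cost does not depend on $p$.

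\begin{lemma}[Change of frame]\label{frame}
Let $\gamma\geq2$, $0<r\leq\ell$ and $0<E'\leq E_0$. Let $Z$ be a measurable subset of a ball of radius $\ell$. Suppose that for each $z\in Z$ there is $U\in\Sigma$ with $U^0\leq\gamma$ and $V(z,U,\Lambda r)\leq E'$. Then
$$I\Big(Z;2\gamma\lambda r,\frac r{2\gamma}\Big)\lesssim\gamma^{10}(\ell/r)^3M\,\Psi(E')^{p/2}.$$
\end{lemma}

\begin{proof}
The set $\{U\in\Sigma:U^0\leq\gamma\}$ is covered by $O(\gamma)$ unit disks centred in it. So it is enough to treat those $z$ for which $U$ can be chosen in one given disk, and to prove the bound with $\gamma^9$ in place of $\gamma^{10}$. Apply the boost that takes the centre of this disk to $\omega_0$. It preserves volume, and changes Euclidean lengths by a factor of at most $2\gamma$. Hence it changes the kernel $|z-z'|^{-6}$ by a factor $O(\gamma^6)$. After the boost we have $U^0\leq\cosh1\leq2$ and $\lambda r\leq|z-z'|\leq r$. Cut the image of $Z$ into $O((\gamma\ell/r)^3)$ sets of diameter at most $r$, rescale, and apply \eqref{M-def} to each.
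\end{proof}

\subsection{The most concentrated point}

Let $\phi,E,Z$ be as in \eqref{M-def}, with $Z$ non-empty. For each $z\in Z$ fix a frame $U_z$ with $U_z^0\leq2$ and $V(z,U_z,\Lambda)\leq E$. Let $\rho(z)$ be the largest $\rho\leq\Lambda$ with $V(z,U_z,\rho)\leq E-\kappa\uE$. Since $\phi$ is smooth, the number $\rho_*:=\inf_Z\rho(z)$ is positive. Choose $z_*\in Z$ with $\rho(z_*)\leq2\rho_*$.

We pass to inertial coordinates in which $z_*=0$ and $U_{z_*}=\omega_0$. This changes lengths by a factor of at most $4$. In the new coordinates $Z\subset B(0,4)$, and up to an absolute constant the quantity to be estimated is at most $I(Z;\lambda/4,4)$. Moreover,
\begin{equation}\label{core}
U_z^0\leq7\quad\hbox{and}\quad V(z,U_z,\rho_*)\leq E-\kappa\uE\qquad\hbox{for all }z\in Z.
\end{equation}
Put $v(\rho):=V(0,\omega_0,\rho)$. Then $v(\Lambda)\leq E$, and $v$ increases by at most $\kappa\uE$ on the interval $[2\rho_*,\Lambda]$ if this interval is non-empty.

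Let $k_*$ be the least integer $k\geq-3$ with $e^{-k-3L_0}<2\rho_*$. We divide $B(0,e^3)$, which contains all the points $z,z'$ under consideration, into shells and a core:
$$A_k:=\{e^{-k-1}\leq|z|<e^{-k}\}\quad(-3\leq k<k_*),\qquad A_{k_*}:=B(0,e^{-k_*}).$$

For $-3\leq k<k_*$, call a positive integer $L$ \emph{admissible} if the interval $[e^{-k-3L},e^{-k+3L}]$ lies in $[2\rho_*,\Lambda]$ and $v$ increases by at most $e^{-13L}\uE$ on it. By the choice of $\Lambda$, $\kappa$ and $k_*$, the integer $L_0$ is admissible. Let $L_k\geq L_0$ be the largest admissible integer, and put $L_{k_*}:=L_0$. If $L$ is admissible for $k$, then $L-1$ is admissible for the neighbouring shells. Also $L_{k_*-1}=L_0$ when $k_*>-3$. Thus
\begin{equation}\label{slow}
|L_k-L_{k+1}|\leq1.
\end{equation}
If $L_k=L$, then $L+1$ is not admissible for $k$. The corresponding interval leaves $[2\rho_*,\Lambda]$ for only $O(L)$ values of $k$. For the other values, $v$ increases on it by more than $e^{-13(L+1)}\uE$, and these intervals have overlap $O(L)$. Therefore
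\begin{equation}\label{count}
\#\{k<k_*:L_k=L\}\lesssim e^{14L}.
\end{equation}
By \eqref{pinch}, for each $k<k_*$ the wave map $z\mapsto\phi(e^{-k-L_k}z)$ satisfies the hypotheses of Theorem \ref{dispersal} with $L=L_k$.

Call a pair $(z,z')$ with $z\in Z\cap A_k$ \emph{near} if $|z-z'|\leq e^{-k-9L_k}$, and \emph{far} otherwise.

\subsection{The near pairs}

We apply Lemma \ref{frame} to $Z\cap A_k$ with
$$\gamma=e^{L_k},\qquad\ell=e^{-k},\qquad r=e^{-k-7L_k}.$$
Since $2\gamma r\leq1/4$ and $r/(2\gamma)\geq e^{-k-9L_k}$, the lemma covers all the near pairs that contribute to $I(Z\cap A_k;\lambda/4,4)$.

If $k<k_*$, then $\Lambda r\leq\frac14e^{-k-L_k}$. So Theorem \ref{dispersal}(i) allows us to take $E'$ with $\Psi(E')=e^{-cL_k}\Psi(E)$. If $k=k_*$, then $\Lambda r\leq\rho_*$. So \eqref{core} allows us to take $E'=E-\kappa\uE$, for which $\Psi(E')\leq e^{-\kappa}\Psi(E)$. Summing with the help of \eqref{count}, we find that the near pairs contribute
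\begin{equation}\label{near}
\lesssim\Big(e^{31L_0-\kappa p/2}+\sum_{L\geq L_0}e^{45L-cLp/2}\Big)M\,\Psi(E)^{p/2}.
\end{equation}
The implied constant is independent of $p$, and the factor in brackets tends to zero as $p\to\infty$.

\subsection{The far pairs}

Let $A_k':=\{e^{-k-2}\leq|z|\leq e^{-k}\}$ for $k<k_*$, and let $A'_{k_*}:=A_{k_*}$. By Theorem \ref{dispersal}(ii) and Lemma \ref{one-scale} there are points $q_k\in N$ such that the quantities $\alpha_k:=(\avg_{A_k'}\dist(\phi,q_k)^p)^{1/p}$ obey
$$\alpha_k^2\lesssim_pe^{-cL_k}\Psi(E)\quad(k<k_*),\qquad\alpha_{k_*}^2\lesssim_pE.$$
Consecutive sets $A_k'$ overlap in a fixed proportion of their volume, so $\dist(q_k,q_{k+1})\lesssim\alpha_k+\alpha_{k+1}$.

Consider the far pairs with $z\in A_k$ and $z'\in A_l$. If $|k-l|\leq1$, they contribute $O_p(e^{54L_k}(\alpha_k+\alpha_l)^p)$. If $|k-l|\geq2$, then $|z-z'|\gtrsim e^{-\min(k,l)}$, and they contribute
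$$\lesssim_pe^{-3|k-l|}\Big(\sum_{j=\min(k,l)}^{\max(k,l)}\alpha_j\Big)^p\lesssim_pe^{-|k-l|}\sum_{j=\min(k,l)}^{\max(k,l)}\alpha_j^p.$$
By \eqref{slow} and \eqref{count}, the total contribution of the far pairs is
$$\lesssim_p\sum_ke^{54L_k}\alpha_k^p\lesssim_p\Big(e^{54L_0}+\sum_{L\geq L_0}e^{68L-cLp/2}\Big)\Psi(E)^{p/2}.$$
Together with \eqref{near}, this gives \eqref{recursion} for large $p$. Proposition \ref{gagliardo} is thus reduced to Theorem \ref{dispersal}.

\section{Reduction to a coercivity estimate}\label{dispersal-sec}

Given $R\geq1$ and $q\in N$, we use the following notation in hyperbolic coordinates:
$$d:=\dist(\phi,q),\qquad\A:=D_{R+3}\setminus D_R,\qquad\beta(s):=\int_\A\big(\e+d^2\big)(s,\omega)\ d\omega.$$
We also fix a smooth cutoff $\zeta:\Sigma\to[0,1]$, equal to $1$ on $D_{R+1}$ and supported in $D_{R+2}$, whose first two derivatives are $O(1)$.

\begin{proposition}[Coercivity of the dissipation]\label{coercive}
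There is $\eta_0>0$ with the following property. Let $R\geq1$ and $q\in N$, and let $\phi$ be a wave map with
$$\eta:=\int_0^5\Big(\int_{D_{R+3}}|\partial_s\phi|^2\ d\omega+\beta(s)\Big)\ ds\leq\eta_0.$$
In case (b), assume also that $\int_{D_{R+3}}\e(s)\,d\omega\leq E_1$ for $0\leq s\leq5$. Then there is $s_0\in[2,3]$ with
$$\int_{D_{R+3}}\e(s_0)\ d\omega\lesssim\eta.$$
\end{proposition}

Neither $\eta_0$ nor the implied constant depends on $R$ or $q$. In case (a) no bound on the energy is assumed.

\begin{proof}[Proof of Theorem \ref{dispersal}, assuming Proposition \ref{coercive}]
Put $\delta:=e^{-12L}\uE$. It is enough to prove (i) with $\lesssim$ in place of $\leq$, since we may then decrease $c$ and increase $L_0$.

\emph{Step 1: the exterior.} Let $\tau:=e^{3L}/3$ and
$$\X:=\{(t,x):|t|\leq\tau,\ |t|+\tfrac14\leq|x|\leq2\tau\}.$$
This set lies in the domain of dependence of the annulus $\frac14\leq|x|\leq e^{3L}$ at $t=0$. By \eqref{isolated}, the energy flux through any achronal surface in $\X$ is at most $4\delta$.

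The time slices of $\X$ are annuli whose inner radius is at most $2/3$ of the outer radius, and they all contain a fixed disk of radius $\tau/4$. Arguing as in Lemma \ref{one-scale}, we find $q\in N$ such that $d=\dist(\phi,q)$ has mean $O(\delta^{1/2})$ on this disk at all times $|t|\leq\tau$. The Poincar\'e--Sobolev inequality holds uniformly on such annuli, so
\begin{equation}\label{ext}
\int_\X d^p\ dz\lesssim_pe^{9L}\delta^{p/2}\qquad(2\leq p<\infty).
\end{equation}

Suppose that $z\in A$ and $|x|\geq|t|+\frac12$. Then $V(z,\omega_0,1/4)\leq4\delta$, which proves (i) for such $z$. By \eqref{ext}, these points contribute $O_p((e^{6L}\delta)^{p/2})$ to the mean in (ii), which is acceptable. The hypotheses and \eqref{ext} are unchanged by time reversal. So it remains to treat, with this same $q$, the set
$$A^+:=\{z\in A:t>0,\ |x|<t+\tfrac12\}.$$

\emph{Step 2: a monotone quantity.} Use hyperbolic coordinates with vertex $z_0=(-1,0)$. If $\varrho$ is the distance from $\omega$ to $\omega_0$, then
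\begin{equation}\label{null}
t+1\pm|x|=e^{s\pm\varrho}.
\end{equation}
Take $R:=L+2$, and consider the region $0\leq s\leq L+1$, $\omega\in D_{R+3}$. The part of it where $e^{s-\varrho}\leq3/4$ lies in $\X$, and includes $[0,L+1]\times\A$. The vector $e^\varrho\partial_t-X$ is future causal or zero, so $T(X,X)\leq e^\varrho T(\partial_t,X)$. Hence for each such $s$,
\begin{equation}\label{ext-hyp}
\int_{D_{R+3}\cap\{e^{s-\varrho}\leq3/4\}}\e(s)\ d\omega\lesssim e^L\delta.
\end{equation}
In particular $\|d(s)\|_{L^2(\A)}$ is a Lipschitz function of $s$, with constant $O((e^L\delta)^{1/2})$. Combining this with the case $p=2$ of \eqref{ext}, we get
\begin{equation}\label{beta}
\beta(s)\lesssim e^{9L}\delta=e^{-3L}\uE\qquad(0\leq s\leq L+1).
\end{equation}
Define
$$H(s):=\int_\Sigma\zeta\,\e(s)\ d\omega+C_0\int_s^{L+1}\beta(s')\ ds'.$$
If $C_0$ is a large enough absolute constant, then \eqref{damped} gives
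\begin{equation}\label{mono}
-H'(s)\geq\int_{D_{R+3}}|\partial_s\phi|^2\ d\omega+\beta(s).
\end{equation}

To estimate $H(0)$, apply \eqref{morawetz} to the region $\{t\geq0,\ s\leq0,\ |x|\leq t+\frac14\}$, on which $X$ is bounded. Its past boundary consists of the disk $\{t=0,\ |x|\leq\frac14\}$ and a piece of null cone lying in $\X$. The flux through the latter is $O(\delta)$. On the disk we have $T(\partial_t,X)\leq(1+O(|x|))T_{00}$, so by \eqref{isolated} the flux through it is at most $V(0,\omega_0,1)+O(\delta)$. The future boundary is the part of $\{s=0\}$ where $e^{-\varrho}\geq3/4$. Using also \eqref{ext-hyp} and \eqref{beta}, we conclude that
\begin{equation}\label{H0}
H(0)\leq E+O(e^{-2L}\uE).
\end{equation}
In particular $\Psi(H(0))\lesssim\Psi(E)$.

\emph{Step 3: decay.} Let $0\leq s\leq L-4$. After a dilation we may use Proposition \ref{coercive} on $[s,s+5]$. By \eqref{mono} we have $\eta\leq H(s)-H(s+5)$. In case (b), the additional hypothesis follows from \eqref{beta}--\eqref{H0} if $L_0$ is large. Thus either $H(s)-H(s+5)\geq\eta_0$, or
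$$H(s+5)\lesssim H(s)-H(s+5)+e^{-2L}\uE.$$
Consequently, unless $H(s+5)=O(e^{-2L}\uE)$, we have
$$H(s)-H(s+5)\gtrsim\min(H(s+5),1).$$
In that event $\log\Psi(H)=H+\log H$ decreases by at least a fixed positive amount between $s$ and $s+5$. Iterating, and recalling that $H$ is non-increasing, we obtain a constant $0<c<1$ such that
\begin{equation}\label{decay}
H(s)\leq\Psi(H(s))\lesssim e^{-cL}\Psi(E)\qquad(L/3\leq s\leq L+1).
\end{equation}

\emph{Step 4: conclusion.} On $A^+$ we have $t+1-|x|>\frac12$ and $e^{L-3}\leq t\leq e^L$. By \eqref{null},
$$L/2-2\leq s\leq L+1,\qquad\varrho\leq L/2+1\qquad\hbox{on }A^+.$$
Applying \eqref{sobolev} to $\zeta d$, and using \eqref{beta} and \eqref{decay}, we obtain
$$\int_{A^+}d^p\ dz\lesssim_p\int_{L/3}^{L+1}e^{3s}\big(H(s)+\beta(s)\big)^{p/2}\ ds\lesssim_pe^{3L}\big(e^{-cL}\Psi(E)\big)^{p/2}.$$
This proves (ii).

For (i), let $z=z_0+e^s\omega\in A^+$ and take $U:=\omega$, so that $U^0=\cosh\varrho\leq e^L$. Use inertial coordinates $(t',y)$ with origin $z_0$ and time direction $U$. Then $V(z,U,1/4)$ is an integral over the disk $\{t'=e^s,\ |y|\leq\frac14\}$, and on this disk
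$$T(U,X)\geq(1-e^{-s}|y|)\,T(U,U)\geq(1-4|y|)\,T(U,U).$$
So $V(z,U,1/4)$ is at most the flux of $T(\cdot,X)$ through the disk. The disk lies to the future of the hyperboloid with parameter $s-1$, and its causal past meets that hyperboloid inside $D(\omega,2)\subset D_R$. Apply \eqref{morawetz} to the part of this causal past that lies above the hyperboloid, and discard the non-negative flux through its null future boundary. This gives $V(z,U,1/4)\leq H(s-1)$, and (i) follows from \eqref{decay}.
\end{proof}

Everything now rests on Proposition \ref{coercive}.

\section{Small energy estimates}\label{small-sec}

Let $P_k$ and $Q_j$ be smooth dyadic Fourier projections to the regions $|\xi|\sim2^k$ and $||\tau|-|\xi||\sim2^j$, where $(\tau,\xi)$ is now the frequency variable dual to $(t,x)$. We quote the following part of the small energy theory of \cite{tao:2,tataru}. It is \cite[Theorem 1.1]{st2}, combined with the embedding $S\subset\dot X^{1,1/2}_\infty$ stated just before that theorem.

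\begin{theorem}[Small energy theory]\label{small}
There is $\eps_*>0$ such that smooth data with values in $N_0$, constant outside a compact set and of energy $E\leq\eps_*$, give rise to a wave map $\Phi:\R^{1+2}\to N_0$ with
$$\|P_kQ_j\Phi\|_{L^2(\R^{1+2})}\lesssim2^{-k-j/2}E^{1/2}\qquad\hbox{for all integers }j,k.$$
\end{theorem}

We deduce that at high frequencies the time derivative controls the whole gradient.

\begin{lemma}[Equipartition]\label{equi}
Let $\phi$ be a wave map into $N$ for which $\mathcal E:=\int_{B(0,20)}|\partial\phi|^2$ is sufficiently small. Then for all $K\geq1$, all $q\in N$ and all measurable $\Omega\subset B(0,1)$,
$$\int_\Omega|\partial\phi|^2\lesssim\int_{B(0,2)}|\partial_t\phi|^2+K^{-1}\mathcal E+K^8|\Omega|\min\Big(\mathcal E,\int_{B(0,2)}\tilde d^{\,2}\Big),$$
where $\tilde d:=\min(\dist(\phi,q),1)$.
\end{lemma}

\begin{proof}
Project $\phi$ to $N_0$. By the energy inequality, the energy at $t=0$ in $\{|x|\leq10\}$ is $O(\mathcal E)$. Choose a circle $|x|=r\in[5,6]$ on which $\int|\partial_x\phi|^2\lesssim\mathcal E$. Its image has length $O(\mathcal E^{1/2})$, and so lies in a normal coordinate chart. In this chart, interpolate linearly in $|x|$ to a point of the image, reached at $|x|=8$, and smooth the result. Cut off the velocity as well. We obtain smooth data of energy $O(\mathcal E)$ that are constant outside a compact set and agree with those of $\phi$ for $|x|\leq4$. The wave map $\Phi$ given by Theorem \ref{small} agrees with the projection of $\phi$ on $B(0,2)$. Note that $\partial\Phi$ has $L^2$ norm $O(\mathcal E^{1/2})$ on every unit ball.

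Let $m_0$ be the dilate by $K$ of a fixed smooth cutoff, so that $m_0=1$ for $|(\tau,\xi)|\leq K$ and $m_0=0$ for $|(\tau,\xi)|\geq2K$. Let $\sigma$ be smooth away from the origin and homogeneous of degree zero, with $\sigma=1$ for $|\tau|\leq|\xi|/4$ and $\sigma=0$ for $|\tau|\geq|\xi|/2$. Split $\partial\Phi=g_0+g_1+g_2$ using the multipliers $m_0$, $(1-m_0)\sigma$ and $(1-m_0)(1-\sigma)$.

The term $g_1$ involves only the pieces $P_kQ_j\Phi$ with $2^k\gtrsim K$ and $j=k+O(1)$. So Theorem \ref{small} gives $\|g_1\|_{L^2}\lesssim K^{-1/2}\mathcal E^{1/2}$.

The term $g_2$ is obtained from $\partial_t\Phi$ by the multiplier $(1-m_0)(1-\sigma)(\tau,\xi)/\tau$. This is the dilate of a fixed symbol of order zero. Hence it is bounded on $L^2$, and its kernel is $O(K^{-1}|z|^{-10})$ for $|z|\geq1$. It follows that
$$\|g_2\|_{L^2(B(0,1))}\lesssim\|\partial_t\phi\|_{L^2(B(0,2))}+K^{-1}\mathcal E^{1/2}.$$

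For $g_0$, split the kernel of $m_0$ smoothly into a part supported in $|z|\leq1$ and a remainder of size $O(K^{-1}(1+|z|)^{-10})$. Moving the derivative onto the first part, we get
$$\|g_0\|_{L^\infty(B(0,1))}\lesssim K^4\|\Phi-y\|_{L^2(B(0,2))}+K^{-1}\mathcal E^{1/2}$$
for any constant vector $y$. We may take $y$ to be the mean of $\Phi$ on $B(0,2)$ and use Poincar\'e's inequality. Alternatively we may take $y$ to be the projection of $q$, in which case $|\Phi-y|\lesssim\tilde d$ on $B(0,2)$. The lemma follows.
\end{proof}

\subsection{Cylinders}\label{cylinders}

We now put ourselves in the setting of Proposition \ref{coercive}, with $\eta\leq1$. The weak type inequality for the Hardy--Littlewood maximal function shows that
\begin{equation}\label{good-time}
\sup_{0<\rho\leq1}\frac1\rho\int_{|s-s_0|<\rho}\Big(\int_{D_{R+3}}|\partial_s\phi|^2\ d\omega+\beta(s)\Big)\ ds\lesssim\eta
\end{equation}
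for all $s_0\in[2,3]$ outside a set of measure at most $1/4$. For such $s_0$ we have in particular $\beta(s_0)\lesssim\eta$. We write
\begin{gather*}
C_r(\omega):=\{|s-s_0|<r\}\times D(\omega,r),\qquad b(\omega,r):=\int_{D(\omega,r)}\e(s_0),\\
\theta(r):=\sup_{\omega\in D_{R+1}}b(\omega,r/2),\qquad\M:=\int_{D_{R+3}}\e(s_0).
\end{gather*}
From now on, integrals and measures in the variables $(s,\omega)$ are taken with respect to $ds\,d\omega$. Our goal is the bound $\M\lesssim\eta$. By \eqref{hyp-energy},
\begin{equation}\label{compare}
b(\omega,r/2)\lesssim\frac1r\int_{C_r(\omega)}\e\lesssim b(\omega,2r)\qquad(r\leq1).
\end{equation}

Let $r\leq10^{-3}$ and $\omega\in D_{R+1}$. The disk $D(\omega,200r)$ is covered by $\A$ together with $O(1)$ disks of radius $r/2$ centred in $D_{R+1}$. Thus
\begin{equation}\label{doubling}
b(\omega,200r)\lesssim\theta(r)+\eta.
\end{equation}
Move the point $(s_0,\omega)$ to $(0,\omega_0)$ by a dilation and a boost, and call the resulting point of spacetime $z_1$. Then
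$$C_r(\omega)\subset B(z_1,2r),\qquad B(z_1,4r)\subset C_{10r}(\omega),\qquad B(z_1,40r)\subset C_{100r}(\omega),$$
and on these sets the vector field $\partial_t-\partial_s$ has size $O(r)$. We apply Lemma \ref{equi} at scale $2r$, and use \eqref{compare} and \eqref{doubling}. This gives a constant $\eps_1>0$ such that if $\theta(r)\leq\eps_1$ and $\eta\leq\eps_1$, then
\begin{equation}\label{equi-cyl}
\begin{split}
\frac1r\int_\Omega\e\lesssim{}&\frac1r\int_{C_{10r}(\omega)}|\partial_s\phi|^2+(K^{-1}+r^2)\,b(\omega,200r)\\
&+K^8\frac{|\Omega|}{r^3}\min\Big(b(\omega,200r),\ \frac1{r^3}\int_{C_{10r}(\omega)}\tilde d^{\,2}\Big)
\end{split}
\end{equation}
for all measurable $\Omega\subset C_r(\omega)$ and all $K\geq1$. We assume from now on that $\eta_0\leq\eps_1$.

We shall sum \eqref{equi-cyl} over an \emph{$r$-net}, by which we mean a maximal $r/2$-separated set of points $\omega_i\in D_R$. The disks $D(\omega_i,r/2)$ cover $D_R$. The disks $D(\omega_i,200r)$ lie in $D_{R+1}$ and have overlap $O(1)$.

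\section{Coercivity for negatively curved targets}\label{neg-sec}

Here we prove Proposition \ref{coercive} in case (a). We use the smooth convex function
$$F:=\sqrt{1+\dist(\cdot,q)^2}-1$$
on $N$. Its Hessian in the radial direction is $(1+F)^{-3}$. The curvature of $N$ lies between two negative constants, so by the Hessian comparison theorem the Hessian in the orthogonal directions is comparable to the metric. Hence, for every tangent vector $Y$,
\begin{equation}\label{hessian}
0\leq\nabla^2F(Y,Y)\lesssim|Y|^2\lesssim\nabla^2F(Y,Y)+1_{\dist(\cdot,q)\geq1}|dF(Y)|^2.
\end{equation}
Put $f:=F(\phi)$ and $\mu:=\sum_i\nabla^2F(\nabla_i\phi,\nabla_i\phi)\geq0$. Then $0\leq f\leq d^2$ and $|\partial_sf|\leq\tilde d\,|\partial_s\phi|$, and \eqref{chain} becomes
\begin{equation}\label{f-eq}
\PP f=\mu+O(|\partial_s\phi|^2).
\end{equation}

\begin{lemma}[Estimates at unit scale]\label{unit}
We have
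\begin{equation}\label{mu}
\int_1^4\int_{D_{R+3}}(\mu+\tilde d^{\,2})\lesssim\eta,
\end{equation}
and for every $\omega_1\in D_{R+1}$,
\begin{equation}\label{f-small}
\int_1^4\int_{D(\omega_1,1)}f\lesssim\eta^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
The contribution of $\A$ to either integral is $O(\eta)$, by the definition of $\beta$. Let $\chi(s)\geq0$ be a smooth cutoff supported in $(0,5)$ and equal to $1$ on $[1,4]$. Integrate \eqref{f-eq} against $\chi^2\zeta^2$, moving $\Delta$ and one derivative of $\partial_s^2$ onto the cutoffs. This gives
$$\int\chi^2\zeta^2\mu\lesssim\eta+\int\chi\zeta\tilde d\,|\partial_s\phi|\lesssim\eta+\eta^{1/2}\|\chi\zeta\tilde d\|_{L^2}.$$
By \eqref{hessian} we have $|\nabla_\omega\tilde d|^2\lesssim\mu$ almost everywhere. So the case $p=2$ of \eqref{sobolev} gives
$$\|\chi\zeta\tilde d\|_{L^2}^2\lesssim\int\chi^2\zeta^2\mu+\eta.$$
These two inequalities imply \eqref{mu}.

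Next let $w:=1/\cosh\varrho_1$, where $\varrho_1$ is the distance to $\omega_1$. Then $\Delta w=-2w^3$, the functions $w$ and $\nabla_\omega w$ are bounded, and $\|w\|_{L^2(\Sigma)}\lesssim1$. Integrating \eqref{f-eq} against $\chi^2\zeta w$ and discarding $\mu\geq0$, we obtain
$$2\int\chi^2\zeta w^3f\lesssim\eta+\int\chi\zeta w|\partial_s\phi|\lesssim\eta^{1/2},$$
which gives \eqref{f-small}.
\end{proof}

By \eqref{mu} and the maximal inequality, we can choose $s_0\in[2,3]$ that obeys both \eqref{good-time} and
\begin{equation}\label{good-mu}
\sup_{0<\rho\leq1}\frac1\rho\int_{|s-s_0|<\rho}\int_{D_{R+3}}\mu\lesssim\eta.
\end{equation}

\begin{lemma}[Estimates at small scales]\label{micro}
For every $\omega\in D_{R+1}$ and $0<r\leq1/2$ there is a measurable set $\Omega\subset C_r(\omega)$ with
$$|\Omega|\lesssim\eta^{1/2}r^3,\qquad\frac1r\int_{C_r(\omega)\setminus\Omega}\e\lesssim\eta^{1/2}.$$
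\end{lemma}

\begin{proof}
Write $C_\rho:=C_\rho(\omega)$, and put $J(\rho):=\inf_{a\in\R}\avg_{C_\rho}|f-a|$. We first show that
\begin{equation}\label{campanato}
J(\rho)\lesssim\eta^{1/2}\qquad(0<\rho\leq1).
\end{equation}
For $\rho=1$ this follows from \eqref{f-small}. Given $\rho$, let $\bar f$ be the average of $f$ in $s$ against a smooth bump function of mass one adapted to $\{|s-s_0|<\rho\}$. By \eqref{good-time} and the Cauchy--Schwarz inequality, $\rho^{-2}\int_{C_\rho}|\partial_sf|\lesssim\eta^{1/2}$. Using also \eqref{f-eq} and \eqref{good-mu}, we obtain
$$\avg_{C_\rho}|f-\bar f|\lesssim\eta^{1/2},\qquad\|\Delta\bar f\|_{L^1(D(\omega,\rho))}\lesssim\eta^{1/2}.$$
Let $h$ be the harmonic function on $D(\omega,\rho)$ with the same boundary values as $\bar f$. The Green function of this disk has mean $O(1)$, uniformly in the pole. Hence $\avg_{C_\rho}|f-h|\lesssim\eta^{1/2}$. The interior gradient estimate for $h$ now gives
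$$J(\nu\rho)\lesssim\nu J(\rho)+\nu^{-3}\eta^{1/2}\qquad(0<\nu\leq1/2).$$
Fixing $\nu$ small and iterating, we obtain \eqref{campanato}.

Take $\rho=2r$, let $a$ attain the infimum in $J(2r)$, and put $\Omega:=C_r\cap\{|f-a|>1\}$. The bound on $|\Omega|$ follows from \eqref{campanato}. With $G(y):=\sqrt{1+y^2}-1$ we have
$$\PP(G(f-a))=G'(f-a)\PP f+G''(f-a)\big(|\nabla_\omega f|^2-|\partial_sf|^2\big).$$
Integrate this against a non-negative cutoff adapted to $C_{2r}$ and equal to $1$ on $C_r$. We have $G(y)\leq|y|$, $|G'|\leq1$ and $0<G''\leq1$, and $G''\gtrsim1$ on $[-1,1]$. Therefore
$$\int_{C_r\setminus\Omega}|\nabla_\omega f|^2\lesssim r^{-2}\int_{C_{2r}}|f-a|+\int_{C_{2r}}\big(\mu+|\partial_s\phi|^2\big)\lesssim r\eta^{1/2}.$$
Finally, \eqref{hessian} gives $\e\lesssim|\partial_s\phi|^2+\mu+|\nabla_\omega f|^2$, and the second claim follows.
\end{proof}

We can now exclude concentration of energy at time $s_0$. Suppose that $r\leq10^{-3}$ and $\theta(r)\leq\eps_1$. Apply \eqref{equi-cyl} to the set $\Omega$ of Lemma \ref{micro}, and use \eqref{good-time} and \eqref{compare}. We obtain
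$$\theta(r)\lesssim K^{-1}+r^2+K^8\eta^{1/2}.$$
Choose $K$ large and $r_1\leq10^{-3}$ small, and then $\eta_0$ small. For $r\leq r_1$, the bound $\theta(r)\leq\eps_1$ then implies $\theta(r)\leq\eps_1/2$. The function $\theta$ is continuous, and tends to zero as $r\to0$ because $\phi$ is smooth. Hence $\theta(r)\leq\eps_1$ for all $r\leq r_1$.

We may therefore apply \eqref{equi-cyl} for any $r\leq r_1$ and $K\geq1$ with $\Omega=C_r(\omega_i)$, and sum over an $r$-net. By \eqref{good-time}, \eqref{compare} and \eqref{mu},
$$\M\lesssim\eta+\sum_ib(\omega_i,r/2)\lesssim\eta+(K^{-1}+r^2)\M+K^8r^{-3}\eta.$$
Fixing $K$ large and $r$ small, we absorb the middle term and conclude that $\M\lesssim\eta$. This proves Proposition \ref{coercive} in case (a), and with it Theorem \ref{main}.

\section{Coercivity for closed targets}\label{closed-sec}

Finally we prove Proposition \ref{coercive} in case (b). Fix any $s_0$ obeying \eqref{good-time}. We shall quote the following facts about a closed target $N$.
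\begin{itemize}
\item (Compactness \cite[Proposition 5.1]{st2}) Let $Q$ be a spacetime cube. Let $\phi_n$ be wave maps whose energies on the time slices of $3Q$ are below a small constant depending on $N$. If $Y\phi_n\to0$ in $L^2(3Q)$ for a smooth timelike vector field $Y$, then a subsequence converges strongly in $H^1(Q)$. The limit is then a weak solution of \eqref{cov}.
\item (Regularity \cite{helein,qing}) A weakly harmonic map from a surface to $N$ is smooth. On the unit disk, if it has finite energy and constant trace, it is smooth up to the boundary.
\item (Rigidity \cite{lemaire}) A smooth harmonic map on the closed unit disk that is constant on the boundary is constant.
\end{itemize}
We decrease $\eps_1$ so that, under the hypotheses of \eqref{equi-cyl}, the smallness condition in the first of these holds for the cube $Q$ of side $4r$ centred at the point $z_1$ of Section \ref{cylinders}.

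\begin{lemma}[No harmonic maps]\label{no-bubble}
There is $0<r_1\leq10^{-3}$ such that $\theta(r_1)\leq\eps_1$ whenever $\eta$ is sufficiently small. Moreover, given $\eps>0$, if $\eta$ is sufficiently small depending on $\eps$, then
\begin{equation}\label{close}
\int_{C_1(\omega)}d^2\leq\eps\qquad\hbox{for all }\omega\in D_R.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the first claim fails. Then there are wave maps $\phi_n$, with their own parameters $R_n,q_n,s_{0,n}$, such that $\eta_n\to0$ and $\theta_n(r_n)=\eps_1$ for some $r_n\to0$. Let $\omega_n$ attain the supremum defining $\theta_n(r_n)$. Since $\beta_n(s_{0,n})\to0$, we have $\omega_n\in D_{R_n+r_n}$ for large $n$. Move $(s_{0,n},\omega_n)$ to $(0,\omega_0)$, take this point as the origin, and dilate by $1/r_n$. The hyperboloid through the origin converges to the plane $t=0$.

By \eqref{good-time} and the bound $E_1$ on the energy, the time derivatives of the rescaled maps tend to zero in $L^2_{\rm loc}$. By the compactness result, a subsequence converges strongly in $H^1_{\rm loc}(\{|t|<2\})$ to a harmonic map on $\R^2$ that is independent of $t$. This map has energy at most $E_1$, and by \eqref{compare} it is not constant. This contradicts $E_1<E_*(N)$.

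Suppose next that \eqref{close} fails at points $\omega_n\in D_{R_n}$, for a sequence with $\eta_n\to0$. Again move $(s_{0,n},\omega_n)$ to $(0,\omega_0)$, carrying the disks and the cutoffs $\zeta_n$ along. Regard $N$ as a subset of Euclidean space. After passing to a subsequence we have $q_n\to q$, and the maps
$$\psi_n:=q_n+\zeta_n(\phi_n-q_n)$$
converge weakly in $H^1$ and strongly in $L^2$ on bounded subsets of $(-1,1)\times\Sigma$. The limit $\psi$ does not depend on $s$.

Fix a point of $\Sigma$. Along a further subsequence, the disk of radius $1/4$ about it either lies in $D_{R_n+1}$ or is disjoint from $D_{R_n}$. In the first event $\psi_n=\phi_n$ there, and the first claim and the compactness result (with $Y=\partial_s$) show that $\psi$ is a harmonic map into $N$ near the point. In the second event $\psi=q$ near the point, because $\int\beta_n\,ds\to0$. Thus $\psi:\Sigma\to N$ is harmonic.

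Identify $\Sigma$ conformally with the unit disk. The averages of $\psi_n-q_n$ in $s$ have compact support and bounded Dirichlet integral, so $\psi-q$ lies in $H^1_0$ of the disk. The regularity and rigidity results show that $\psi\equiv q$. Since $\psi_n=\phi_n$ on $C_1(\omega_n)$, we get $\int_{C_1(\omega_n)}d^2\to0$, a contradiction.
\end{proof}

It remains to convert this into a linear estimate. Choose a small constant $d_0>0$ and a smooth function $F$ on $N$ that equals $\frac12\dist(\cdot,q)^2$ on the ball of radius $d_0$ about $q$. We can arrange, uniformly in $q$, that $\nabla^2F(Y,Y)\geq\frac12|Y|^2$ on this ball and that $|\nabla^2F|\lesssim1$ everywhere. Then $|F(\phi)|\lesssim d^2$ and $|dF|\lesssim d$ along $\phi$.

Let $r\leq r_1$. Let $\chi(s)\geq0$ be a cutoff adapted to $\{|s-s_0|<r\}$ and equal to $1$ for $|s-s_0|\leq r/2$. Put
$$\Omega:=\{(s,\omega):|s-s_0|<r,\ \omega\in D_R,\ d>d_0\}.$$
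Integrating \eqref{chain} against $\chi^2\zeta^2$, as in the proof of Lemma \ref{unit}, gives
$$\int\chi^2\zeta^2\e\lesssim\eta+r^{-1}\eta^{1/2}\|\chi\zeta d\|_{L^2}+\int_\Omega\e.$$
By \eqref{sobolev} we have $\|\chi\zeta d\|_{L^2}^2\lesssim\int\chi^2\zeta^2\e+\eta$. Hence $\int\chi^2\zeta^2\e\lesssim r^{-2}\eta+\int_\Omega\e$, and then \eqref{hyp-energy} gives
$$\M\lesssim r^{-3}\eta+\frac1r\int_\Omega\e.$$
By Lemma \ref{no-bubble}, we may apply \eqref{equi-cyl} to the sets $\Omega\cap C_r(\omega_i)$, and each of them has measure $O(\eps)$. Summing over an $r$-net, we obtain
$$\M\lesssim r^{-3}\eta+\big(K^{-1}+r^2+K^8r^{-3}\eps\big)\M,$$
with an implied constant independent of $K$, $r$ and $\eps$. Choose $K$ large and $r$ small, then $\eps$ small, and finally $\eta_0$ small. We conclude that $\M\lesssim\eta$. This proves Proposition \ref{coercive} in case (b), and hence Theorem \ref{closed}.

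\end{document}
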